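\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rist}{Rist}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\let\le\leqslant
\let\ge\geqslant

\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}

\begin{document}

\title{The profinite genus of groups\\ arising from bounded automata}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the finitely generated residually finite groups that have the same finite quotients as a given finitely generated weakly branch group $\Gamma$ of bounded automata. We prove that there are continuum many of them, under a condition on torsion which holds for all $p$-groups and for all torsion-free self-similar groups. In particular the first Grigorchuk group, the Gupta--Sidki groups and the Basilica group are not profinitely rigid. For the Grigorchuk group we find continuum many just infinite $2$-groups in its genus whose growth functions are intermediate and pairwise incomparable. The iterated monodromy group of a postcritically finite polynomial $z^2+c$ turns out to be profinitely rigid only for $c=0$ and $c=-2$.

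The proof rests on a discrete counterpart of Pink's semirigidity theorem: the recursion defining the generators can be altered far from the root so that the relations between them change, but the group they generate does not.
\end{abstract}

\tableofcontents

\addtocounter{section}{-1}
\section{Introduction}

Let $\Gamma$ be a finitely generated residually finite group, and let $\widehat\Gamma$ be its profinite completion. The \emph{genus} of $\Gamma$ is the set of isomorphism classes of finitely generated residually finite groups $\Lambda$ with $\widehat\Lambda\cong\widehat\Gamma$. The group $\Gamma$ is \emph{profinitely rigid} if its genus has only one element, that is, if its finite quotients determine it.

Let $T$ be the rooted tree of finite words over a finite alphabet. If the alphabet is $\{0,1\}$, write $\sigma$ for the automorphism which changes the first letter, and $(g_0,g_1)$ for the automorphism which acts by $g_0$ and $g_1$ on the two halves of~$T$. The \emph{first Grigorchuk group} $\GG$ is generated by the elements
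\begin{equation}\label{Grig}
a=\sigma,\qquad b=(a,c),\qquad c=(a,d),\qquad d=(1,b)=bc.
\end{equation}
It is a just infinite branch $2$-group of intermediate growth \cite{G80}, \cite{G84}, \cite{G00}. Its maximal subgroups all have finite index \cite{Pe}, so that no proper subgroup is dense in $\widehat\GG$. As far as we know, it has remained open whether $\GG$ is profinitely rigid. We show that it is not:

\begin{Thm}\label{ThmGrig}
There is a family of $2^{\aleph_0}$ residually finite $3$-generated groups with profinite completion $\widehat\GG$ such that
\begin{enumerate}
\item[(a)] each of them is a just infinite $2$-group of intermediate growth, and
\item[(b)] no two of them have comparable growth functions.
\end{enumerate}
In particular no two of them are quasi-isometric.
\end{Thm}

This is a case of a general result. The elements (\ref{Grig}) are \emph{bounded automata}: each has only finitely many different sections, and a bounded number of non-trivial sections on each level. For a group $\Gamma\subset\Aut(T)$ and a vertex $v$, let $\Gamma^v$ be the group which the stabilizer of $v$ induces on the subtree below~$v$. Let $\Rist(v)$ be the group of elements of $\Gamma$ that act only on this subtree. The group $\Gamma$ is \emph{weakly branch} if it is transitive on every level and all $\Rist(v)$ are non-trivial.

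\begin{Thm}\label{ThmMain}
Let $\Gamma$ be a finitely generated weakly branch group of bounded automata. Assume one of the following:
\begin{enumerate}
\item[(a)] All groups $\Gamma^v$ are torsion-free.
\item[(b)] For some prime $p$, every finite subgroup of every $\Gamma^v$ is a $p$-group, and every $\Rist(v)$ contains an element of order~$p$.
\end{enumerate}
Then the genus of $\Gamma$ has cardinality $2^{\aleph_0}$.
\end{Thm}

Condition (a) holds if $\Gamma$ is self-similar and torsion-free, as is the Basilica group \cite{GZ}. Condition (b) holds if $\Gamma$ is a $p$-group, as are $\GG$ and the Gupta--Sidki groups \cite{GS}, \cite{BGS}. For the discrete iterated monodromy groups of quadratic polynomials we obtain a complete answer:

\begin{Thm}\label{ThmQuad}
Let $z^2+c$ be a postcritically finite polynomial over $\mathbb{C}$. Its iterated monodromy group is profinitely rigid if $c\in\{0,-2\}$. For every other $c$ its genus has cardinality $2^{\aleph_0}$.
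\end{Thm}

The idea comes from Pink \cite{Pi}, who studied the closures in $\Aut(T)$ of the groups in Theorem \ref{ThmQuad}. His \emph{semirigidity} theorem says that the recursion for the generators matters only up to conjugacy: any elements which satisfy it in this weak sense generate the same closed group, up to conjugacy. He also notes that the tuple of generators is in general not determined. So a recursion carries more information than the group it defines, and the surplus is absorbed by subgroups that act on one subtree at a time.

We carry this over to the discrete group and use the surplus to manufacture new groups. Two changes are needed. Conjugating the generators is not enough, because for the Basilica group it never alters the relations between them \cite[Thm.~2.5.6]{Pi}. And the Frattini argument \cite[Lem.~1.3.2]{Pi} yields only a dense subgroup, whereas we need the whole group. The steps are these:

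\begin{enumerate}
\item[$\bullet$] We alter the sections of the generators on one level of the tree, and prove that the new elements generate exactly $\Gamma$ but satisfy different relations: see Theorem \ref{SemiRigid}. This part applies to any weakly branch group in which a vertex stabilizer splits suitably.

\item[$\bullet$] For bounded automata we produce such splittings, compatibly with all relations up to any given length: see Proposition \ref{Split}. Hence every generating tuple of $\Gamma$ is a limit of inequivalent generating tuples of~$\Gamma$.

\item[$\bullet$] We show that a generic limit of generating tuples of a residually finite group is again residually finite and has the same finite quotients: see Lemma \ref{GenericGenus}. This gives Theorem \ref{ThmMain}, which is proved in Subsection \ref{Genus}.

\item[$\bullet$] Larger alterations make the balls of some radius very large, which gives Theorem \ref{ThmGrig}: see Subsection \ref{Size}.

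\item[$\bullet$] In Section \ref{Quadratic} we verify the hypotheses of Theorem \ref{ThmMain} for quadratic polynomials, treating the periodic and the strictly pre-periodic case separately.
\end{enumerate}

The closest earlier work is that of Nekrashevych \cite{N07}, \cite{N14}. By varying the recursion of the iterated monodromy group of $z^2+i$ from level to level, he obtained a Cantor set of $3$-generated groups with isomorphic profinite completions, and showed that growth is not a profinite invariant. Thus the case $c=\pm i$ of Theorem \ref{ThmQuad}, and the idea of changing a recursion far from the root, are due to him. His argument concerns that particular family, which does not contain~$\GG$. Other uncountable genera were constructed by Pyber \cite{Py}, Nikolov--Segal \cite{NS} and, among branch groups, by Kionke--Schesler \cite{KS}. Those groups were designed for the purpose, whereas here $\Gamma$ is given. For profinitely rigid groups see Bridson--McReynolds--Reid--Spitler \cite{BMRS}. Pink's theorem has been extended to unicritical polynomials by Adams--Hyde \cite{AH} and to a class of cubic polynomials by Hlushchanka--Lukina--Wardell \cite{HLW}. These results concern closures and do not compare the finite quotients of the discrete groups.

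Several of our tools are known. Category arguments in the space of marked groups go back to Champetier \cite{Ch}. A group which is a limit of its own markings is called \emph{condensed} by Osin \cite{Os}, and we prove that the groups in Theorem \ref{ThmMain} are condensed. Lifting sections to a free product is familiar from finitely presented covers of contracting groups \cite{BGH}. Generating sets of $\GG$ with very large balls appear in Bartholdi--Erschler \cite{BE}, and incomparable growth functions in \cite{G84}.

Some questions remain. Our method says nothing about a group which has torsion while its deep rigid stabilizers have none, and we do not know whether such a weakly branch group of bounded automata can be profinitely rigid. We also do not know whether the genus of $\GG$ contains a group with an element of infinite order, or a non-amenable group.

\numberwithin{equation}{subsection}

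\section{Generalities}

\subsection{Basics}

Fix a finite alphabet $X$ with at least two letters, and let $T$ be the tree of finite words over~$X$. Its \emph{level} $n$ is $X^n$. The subtree $T_v$ consists of the words beginning with $v$, which are said to lie \emph{below}~$v$. Automorphisms act on the left. The \emph{section} of $g\in\Aut(T)$ at $v$ is the automorphism $g|_v$ defined by $g(vw)=g(v)\,g|_v(w)$. Sections satisfy
\begin{equation}\label{SecRule}
(gh)|_v\ =\ g|_{h(v)}\;h|_v .
\end{equation}
We write $[x,y]:=x^{-1}y^{-1}xy$, and $C_p$ for the cyclic group of order~$p$.

Let $\Gamma\subset\Aut(T)$ be a subgroup. It is residually finite, because the levels are finite. Recall that $\Gamma^v$ is the image of the stabilizer of $v$ in $\Aut(T_v)$, and that $\Rist(v)$ consists of the elements of $\Gamma$ which fix all vertices outside~$T_v$. We identify $\Rist(v)$ with a normal subgroup of $\Gamma^v$. It fixes the whole level of $v$, and it commutes with $\Rist(w)$ for every other vertex $w$ on that level.

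\subsection{Rigid stabilizers}

In this subsection $\Gamma$ is weakly branch. The three lemmas are standard; the second is the double commutator argument of \cite{G00}.

\begin{Lem}\label{NotSolv}
No group $\Rist(v)$ is solvable.
\end{Lem}

\begin{Proof}
Assume that the $\ell$-th derived subgroup $\Rist(v)^{(\ell)}$ is non-trivial for all $v$; this holds for $\ell=0$. Choose $g\ne1$ in $\Rist(v)^{(\ell)}$, a vertex $w$ moved by $g$, and $h\ne1$ in $\Rist(w)^{(\ell)}\subset\Rist(v)^{(\ell)}$. Then $[g,h]\ne1$, so the assumption holds for $\ell+1$.
\end{Proof}

\begin{Lem}\label{DoubleComm}
Let $M\subset\Gamma$ be a subgroup which is normalized by $\Rist(v)$ and does not fix~$v$. Then $M$ contains $[\Rist(v),\Rist(v)]$.
\end{Lem}

\begin{Proof}
Take $g\in M$ moving $v$, and $x,y\in\Rist(v)$. Then $[g,x]=(g^{-1}x^{-1}g)\,x$ lies in~$M$. The first factor lies in $\Rist(g^{-1}v)$ and so commutes with $x$ and~$y$. Thus $[x,y]=[[g,x],y]\in M$.
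\end{Proof}

\begin{Lem}\label{pGroups}
If every $\Rist(v)$ contains an element of order $p$, then every finite $p$-group embeds into every $[\Rist(v),\Rist(v)]$.
\end{Lem}

\begin{Proof}
Suppose that a group $P$ embeds into all rigid stabilizers. Take $g\in\Rist(v)$ of order $p$ and a vertex $w$ moved by~$g$. Then $g$ and a copy of $P$ in $\Rist(w)$ generate a copy of $P\wr C_p$ in $\Rist(v)$. By induction all iterated wreath products of $C_p$ embed into $\Rist(v)$. These are the Sylow $p$-subgroups of the symmetric groups of $p$-power degree, so all finite $p$-groups embed.

Finally, a $p$-group $P$ of order $n$ embeds diagonally into the commutator subgroup of the $p$-group $P\wr C_n$. Indeed $(x,\ldots,x)$ is a commutator of $(1,x,\ldots,x^{n-1})$ with a generator of~$C_n$.
\end{Proof}

\subsection{Marked groups}\label{Marked}

Let $F$ be a free group with a fixed finite basis. The normal subgroups of $F$ form a compact metrizable space. A basic neighborhood of $N$ consists of the normal subgroups that contain the same words of length $\le R$ as~$N$. Let $\beta_N(n)$ be the number of elements of length $\le n$ in $F/N$. For fixed $n$ it is a locally constant function of~$N$.

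Let $\Gamma$ be a residually finite quotient of~$F$. Let $\I$ be the set of kernels of all surjections $F\to\Gamma$, and let $Z$ be its closure. We say that a \emph{generic} $N\in Z$ has some property if it holds on a countable intersection of dense open subsets of~$Z$. Any open subset of $Z$ which contains $\I$ is dense.

\begin{Lem}\label{GenericGenus}
For generic $N\in Z$ the group $F/N$ is residually finite and has profinite completion isomorphic to~$\widehat\Gamma$.
\end{Lem}

\begin{Proof}
For a finite group $Q$, regard $h_Q(N):=\Hom(F/N,Q)$ as a subset of the finite set $\Hom(F,Q)$. If a homomorphism is non-trivial on a word in $N$, it is non-trivial on every $N'$ containing that word. Hence $h_Q(N')\subset h_Q(N)$ for all $N'$ near~$N$.

On the dense subset $\I$ the cardinality of $h_Q(N)$ is $n_Q:=|\Hom(\Gamma,Q)|$. Therefore it is at least $n_Q$ everywhere on~$Z$. It follows that the set $O_Q\subset Z$ on which it equals $n_Q$ is open and contains $\I$, and that $h_Q$ is locally constant on~$O_Q$.

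Suppose that $N$ lies in $O_Q$ for all~$Q$. Induction on $|Q|$ shows that $F/N$ and $\Gamma$ have the same number of surjections onto each~$Q$. So they have the same finite quotients. Finitely generated groups with the same finite quotients have isomorphic profinite completions \cite{DFPR}.

For $x\in F$ let $V_x$ be the set of $N\in Z$ such that either $x\in N$, or for some $Q$ we have $N\in O_Q$ and some member of $h_Q(N)$ is non-trivial on~$x$. This set is open by local constancy. It contains $\I$ because $\Gamma$ is residually finite. If $N$ lies in all $V_x$, then $F/N$ is residually finite.
\end{Proof}

\begin{Lem}\label{GenericProps}
If $\Gamma$ is a $p$-group, or is just infinite, or has subexponential growth, then the same is true of $F/N$ for generic $N\in Z$.
\end{Lem}

\begin{Proof}
For each $x\in F$ the condition that $x^{p^k}\in N$ for some $k$ is open. This settles the first case.

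Next consider the condition that either $x\in N$, or $N$ and $x$ normally generate a subgroup of finite index. It is open, because a subgroup of finite index in $F$ is finitely generated, so that only finitely many elements of $N$ are needed. If it holds for all $x$, every proper quotient of $F/N$ is finite. Moreover $F/N$ is generically infinite by Lemma \ref{GenericGenus}.

Finally, since $\beta_N$ is submultiplicative, the growth is subexponential if and only if for every $k\ge1$ there is an $n$ with $\beta_N(n)<(1+1/k)^n$. For each $k$ this condition is open.
\end{Proof}

\begin{Prop}\label{Continuum}
If $\I$ has no isolated point, the genus of $\Gamma$ has cardinality $2^{\aleph_0}$.
\end{Prop}

\begin{Proof}
The space $Z$ is then perfect, so the generic set of Lemma \ref{GenericGenus} has cardinality $2^{\aleph_0}$. Each isomorphism class accounts for only countably many of its points. On the other hand, there are only $2^{\aleph_0}$ finitely generated groups.
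\end{Proof}

\subsection{Free products}

The following is a variant of an argument of M.~Hall \cite{Ha}.

\begin{Lem}\label{Hall}
Let $E$ be a free product of finitely many groups, each finite or infinite cyclic. Let $E_1\supset E_2\supset\ldots$ be subgroups whose intersection $E_\infty$ is not finitely generated. Then there is a subgroup $D\subset E_\infty$ such that:
\begin{enumerate}
\item[(a)] $D$ is a free product of finitely many, and at least three, non-trivial groups, each finite or infinite cyclic.
\item[(b)] $D$ is a free factor of $E_n$ for all large~$n$.
\end{enumerate}
\end{Lem}

\begin{Proof}
The group $E$ acts without inversions on a tree $\Theta$ with trivial edge stabilizers and finite vertex stabilizers. By Bass--Serre theory \cite[Ch.~I, \S5]{Se}, any subgroup of $E$ is the free product of the vertex groups of its quotient graph and the fundamental group of that graph. For $E_\infty$ there must be infinitely many non-trivial factors. Hence $E_\infty\backslash\Theta$ has a finite connected subgraph $Y$ whose fundamental group $D$, as a graph of groups, satisfies~(a). We realize $D$ inside $E_\infty$ by lifting a maximal subtree of $Y$ and the remaining edges of $Y$ to~$\Theta$.

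For any two vertices or edges of $\Theta$, only finitely many elements of $E$ carry the first to the second. For large $n$, those which lie in $E_n$ lie in~$E_\infty$. Applying this to the chosen lifts, we see that for large $n$ the graph $Y$ embeds into $E_n\backslash\Theta$ with unchanged vertex groups. We may extend the maximal subtree and the lifts from $Y$ to $E_n\backslash\Theta$. The resulting free product decomposition of $E_n$ then includes that of $D$, proving~(b).
\end{Proof}

\section{Semirigidity}

In this section $\Gamma$ is any weakly branch group, and $\pi\colon F\to\Gamma$ is a surjection from a free group. We let $F$ act on $T$ through~$\pi$. We also fix a vertex $u$, with stabilizer $F_u\subset F$, and let $\rho\colon F_u\to\Gamma^u$ be the natural surjection.

\subsection{Twisting the recursion}

Let $L$ be the level of~$u$. For every $w\in L$ choose $t_w\in F$ with $t_wu=w$, taking $t_u=1$. For $x\in F$ and $w\in L$ put $x_w:=t_{xw}^{-1}\,x\,t_w\in F_u$. Then $(xy)_w=x_{yw}\,y_w$. Every vertex on or below $L$ is uniquely of the form $t_w\zeta$ with $w\in L$ and $\zeta\in T_u$, and
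\begin{equation}\label{Rec}
\pi(x)(t_w\zeta)\ =\ t_{xw}\,\rho(x_w)\,\zeta .
\end{equation}
This is the recursion for $\pi$ on the level~$L$. We will change the homomorphism $\rho$ in it.

By a \emph{splitting at $u$} we mean a surjection $\tau\colon F_u\to D*H$ onto a free product, such that $\rho=\bar\rho\circ\tau$ for a homomorphism $\bar\rho\colon D*H\to\Gamma^u$ which is trivial on~$D$. For the rest of the section we assume that one is given.

Consider a vertex $u'$ below $u$ and a homomorphism $\chi\colon D\to\Rist(u')\subset\Gamma^u$. Let $\rho^\chi\colon F_u\to\Gamma^u$ be $\tau$ followed by the homomorphism which is $\chi$ on $D$ and $\bar\rho$ on~$H$. Define a homomorphism $\pi^\chi\colon F\to\Aut(T)$ by letting $\pi^\chi(x)$ act like $\pi(x)$ down to the level $L$, and below it by
\begin{equation}\label{RecTw}
\pi^\chi(x)(t_w\zeta)\ :=\ t_{xw}\,\rho^\chi(x_w)\,\zeta .
\end{equation}
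Let $J\subset\Rist(u)$ be the normal closure of $\chi(D)$ in $\Gamma^u$, and put $J_w:=\pi(t_w)J\pi(t_w)^{-1}\subset\Rist(w)$.

\begin{Lem}\label{TwBasic}
\begin{enumerate}
\item[(a)] For all $x\in F$ we have $\pi^\chi(x)\in\pi(x)\cdot\prod_{w\in L}J_w$. In particular $\pi^\chi(x)$ lies in $\Gamma$ and acts like $\pi(x)$ on the level of~$u'$.
\item[(b)] The homomorphism $\rho^\chi\colon F_u\to\Gamma^u$ is surjective.
\item[(c)] If $\pi(x)=1$ and $\tau$ is trivial on all conjugates of $x$, then $\pi^\chi(x)=1$.
\end{enumerate}
\end{Lem}

\begin{Proof}
The homomorphisms $\rho$ and $\rho^\chi$ agree modulo $J$, so the first statement of (a) follows by comparing (\ref{Rec}) and (\ref{RecTw}). The second follows because $J$ is generated by conjugates of subgroups of $\Rist(u')$ and hence fixes the level of~$u'$. For (b) note that $\bar\rho$ is surjective and trivial on $D$, so that $\bar\rho(H)=\Gamma^u$. In (c) the element $x$ fixes $L$, so every $x_w$ is a conjugate of $x$, and $\rho^\chi(x_w)=1$.
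\end{Proof}

\subsection{Generation}

We need an element of $\pi^\chi(F)$ that acts only below~$u$. A word with this property for $\pi$ usually loses it for $\pi^\chi$. But if $u'$ is well placed, the errors outside $T_u$ lie in a solvable group, and commutators remove them.

\begin{Lem}\label{SmallSupport}
For any $\ell\ge1$ there exist $z\in F_u$ with $\pi(z)\in\Rist(u)$ and a vertex $u_0$ below $u$ with the following property. Let $u'$ lie below $u_0$, and let $\chi\colon D\to\Rist(u')$ have solvable image of derived length $\le\ell$. Then $\pi^\chi(z)$ lies in $\Rist(u)$ and moves~$u'$.
\end{Lem}

\begin{Proof}
By Lemma \ref{NotSolv} there are $z_1,\ldots,z_k\in F$ with $\pi(z_i)\in\Rist(u)$, and an element $z$ in the $\ell$-th derived subgroup of $\langle z_1,\ldots,z_k\rangle$, such that $\pi(z)\ne1$.

For every $i$ and every $w\in L$ other than $u$, write
$$\tau\bigl((z_i)_w\bigr)\ =\ (h_1d_1h_1^{-1})\cdots(h_md_mh_m^{-1})\cdot h$$
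with $d_j\in D$ and $h_j,h\in H$. Since $\pi(z_i)$ is trivial on $T_w$, we have $\bar\rho(h)=\rho((z_i)_w)=1$. Let $\Sigma\subset\Gamma^u$ be the finite set of all elements $\bar\rho(h_j)$ that occur here. It does not depend on $u'$ or $\chi$, and we have
\begin{equation}\label{Errors}
\rho^\chi\bigl((z_i)_w\bigr)\ \in\ P:=\bigl\langle\, g\,\chi(D)\,g^{-1}\bigm| g\in\Sigma\,\bigr\rangle
\qquad\hbox{for all $i$ and all $w\ne u$.}
\end{equation}

Start with a vertex moved by $\pi(z)$, and go through the elements $g^{-1}g'$ with $g,g'\in\Sigma$ one by one. If such an element is non-trivial on the subtree below the current vertex, pass to a vertex of that subtree which it moves. Let $u_0$ be the vertex reached at the end. Then for any $u'$ below $u_0$, the element $\pi(z)$ moves $u'$, and every $g^{-1}g'$ either is trivial on $T_{u'}$ or moves~$u'$.

It follows that any two of the groups $g\chi(D)g^{-1}$ in (\ref{Errors}) are either equal or act on disjoint subtrees. So $P$ is a direct product of copies of $\chi(D)$ and has derived length $\le\ell$. For $w\ne u$ the map $x\mapsto\rho^\chi(x_w)$ is a homomorphism on $\langle z_1,\ldots,z_k\rangle$, because this group fixes~$w$. Its image lies in $P$, so it is trivial on~$z$. Thus $\pi^\chi(z)$ acts only below~$u$. By Lemma \ref{TwBasic} (a) it lies in $\Gamma$ and moves~$u'$.
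\end{Proof}

\begin{Thm}\label{SemiRigid}
Let $\ell$ and $u_0$ be as in Lemma \ref{SmallSupport}, and let $u'$ lie below~$u_0$. Let
$$\chi\colon D\longrightarrow[\Rist(u'),\Rist(u')]$$
be a non-trivial homomorphism with solvable image of derived length $\le\ell$. Then:
\begin{enumerate}
\item[(a)] The image of $\pi^\chi$ is~$\Gamma$.
\item[(b)] The kernel of $\pi^\chi$ differs from that of~$\pi$.
\end{enumerate}
\end{Thm}

\begin{Proof}
The group $M:=\pi^\chi(F)\cap\Rist(u)$ is normalized by $\pi^\chi(F_u)$, which acts on $T_u$ through~$\rho^\chi$. By Lemma \ref{TwBasic} (b) it is therefore a normal subgroup of~$\Gamma^u$. It contains $\pi^\chi(z)$, which moves~$u'$. By Lemma \ref{DoubleComm} it contains $\chi(D)$, and hence~$J$.

Since $(t_w)_u=1$, the elements $\pi^\chi(t_w)$ and $\pi(t_w)$ agree on~$T_u$. Thus $J_w=\pi^\chi(t_w)J\pi^\chi(t_w)^{-1}$ lies in $\pi^\chi(F)$ for every $w\in L$. Now Lemma \ref{TwBasic} (a) shows that $\pi^\chi(F)=\pi(F)$, proving~(a).

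For (b) choose $x\in F_u$ such that $d:=\tau(x)$ lies in $D$ and $\chi(d)\ne1$. Then $\pi(x)$ is trivial on $T_u$, and so commutes with $\pi(z)\in\Rist(u)$. But $\pi^\chi(x)$ acts on $T_u$ as the non-trivial element $\chi(d)\in\Rist(u')$, while $\pi^\chi(z)$ moves~$u'$. These two do not commute. So $[x,z]$ lies in the kernel of $\pi$ and not in that of~$\pi^\chi$.
\end{Proof}

\section{Bounded automata}

An automorphism $g$ of $T$ is a \emph{bounded automaton} if it has finitely many different sections and the number of $v\in X^n$ with $g|_v\ne1$ is bounded independently of~$n$. By (\ref{SecRule}) the bounded automata form a group. In this section $\Gamma$ is a finitely generated weakly branch group of bounded automata, and $\pi\colon F\to\Gamma$ is any surjection from a free group with finite basis~$S$.

\subsection{Basic properties}\label{BoundedBasic}

An automorphism is \emph{rooted} if its sections at all letters are trivial. The rooted automorphisms form a finite group~$A$. For $x,y\in X$ let $\D(x,y)$ be the set of automorphisms $h$ with
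$$h(x)=y,\qquad h|_x=h,\qquad\hbox{and}\qquad h|_{x'}\in A\ \hbox{ for all letters }x'\ne x.$$
We call these \emph{directed}. Such an element is determined by its action on $X$ and its rooted sections, and these can be prescribed. So $\D(x,y)$ is finite and non-empty. By (\ref{SecRule}) we have $\D(y,y')\,\D(x,y)\subset\D(x,y')$ and $\D(x,y)^{-1}=\D(y,x)$. If $h\in\D(x,y)$ is rooted, then $h=1$ and $x=y$. Otherwise $h$ determines $x$ and~$y$.

The following is known from Sidki \cite{Si} and \cite{BKN}; we include the short proof.

\begin{Lem}\label{Normal}
After replacing $X$ by $X^k$ for a suitable $k\ge1$, for every $s\in S\cup S^{-1}$ all sections of $\pi(s)$ at non-empty words are rooted or directed.
\end{Lem}

\begin{Proof}
Form the finite graph whose vertices are the non-trivial sections of the elements $\pi(s)$, with an arrow $g\to g|_x$ for every letter $x$ such that $g|_x\ne1$. The number of paths of length $n$ is bounded. So two different cycles can neither meet nor be joined by a path. Let $k$ be at least the number of vertices and divisible by all cycle lengths, and use $X^k$ as the alphabet.

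A vertex from which no cycle can be reached is now rooted. A vertex $h$ on a cycle is directed: one word of length $k$ leads around the cycle back to $h$, and all others leave the cycle for good. Any path of length at least $k$ meets a cycle, so it ends in a vertex of one of these two kinds.
\end{Proof}

This replacement only discards some levels of $T$, and $\Gamma$ remains weakly branch. We make it in the next two subsections. The splitting constructed there is also a splitting for the original tree.

\subsection{Lifting of sections}

Fix a letter $o$ and consider the finite group $B:=\D(o,o)$. For each letter $x$ choose $p_x\in\D(o,x)$, with $p_o=1$. Let $E$ be the free product of $A$, $B$, and the free group on symbols $\tilde p_x$ for $x\ne o$, and set $\tilde p_o:=1$. Let $\varepsilon\colon E\to\Aut(T)$ be the homomorphism which is the inclusion on $A$ and $B$ and sends $\tilde p_x$ to~$p_x$. Every finite subgroup of $E$ is conjugate into $A$ or $B$, so $\varepsilon$ is injective on it.

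We lift a rooted element $h$ to $\tilde h:=h\in A\subset E$, and an element $h\in\D(x,y)$ to
$$\tilde h\ :=\ \tilde p_y\cdot(p_y^{-1}hp_x)\cdot\tilde p_x^{-1},$$
where the middle factor lies in~$B$. The two rules agree for $h=1$, and $\varepsilon(\tilde h)=h$. Lifting respects inverses, products in $A$, and products $\D(y,y')\times\D(x,y)\to\D(x,y')$.

For any non-empty word $v$ and any $x\in F$ we define $\lambda(x,v)\in E$ by
\begin{equation}\label{Lambda}
\lambda(s,v):=\widetilde{\pi(s)|_v}\quad\hbox{for $s\in S\cup S^{-1}$,}\qquad
\lambda(xy,v):=\lambda(x,yv)\,\lambda(y,v).
\end{equation}
Then $\varepsilon(\lambda(x,v))=\pi(x)|_v$.

\begin{Lem}\label{ShortRel}
If $x\in\ker\pi$ has length $\le R$ and $v$ has length $m\ge2R+1$, then $\lambda(x,v)=1$.
\end{Lem}

\begin{Proof}
Write $x=s_j\cdots s_1$ with $j\le R$ and $s_i\in S\cup S^{-1}$. Put $v_0:=v$ and $v_i:=s_iv_{i-1}$ and $h_i:=\pi(s_i)|_{v_{i-1}}$. Then $v_j=v$ and $h_j\cdots h_1=1$, and we must show that $\tilde h_j\cdots\tilde h_1=1$. This is clear if all $h_i$ are rooted. Otherwise, after a cyclic permutation, we may assume that $h_1$ is not rooted. By Lemma \ref{Normal} all letters of $v_0$ after the first are then equal to one letter~$y_0$.

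We claim that there are letters $y_i$ such that $h_i\in\D(y_{i-1},y_i)$ and all letters of $v_i$ after position $2i+1$ are equal to~$y_i$. Assume the statement on $v_{i-1}$, and let $h$ be the section of $\pi(s_i)$ at the first $2i-1$ letters of~$v_{i-1}$. If $h\in\D(y_{i-1},y)$ for some $y$, then $h$ turns each remaining letter into $y$, and $h_i=h$. So we can take $y_i:=y$. If not, then $h|_{y_{i-1}}$ is rooted, and so $h|_{y_{i-1}y_{i-1}}=1$. As $m\ge2i+1$, it follows that $h_i=1$ and that the letters after position $2i+1$ are unchanged. So we can take $y_i:=y_{i-1}$. This proves the claim.

By the claim, lifting respects the product $h_j\cdots h_1=1$.
\end{Proof}

\subsection{Splitting of vertex stabilizers}

\begin{Prop}\label{Split}
For every $R\ge1$ there exist a vertex $u$ and a splitting $\tau\colon F_u\to D*H$ at $u$ such that:
\begin{enumerate}
\item[(a)] $\tau$ is trivial on all conjugates of all elements of $\ker\pi$ of length $\le R$.
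\item[(b)] $D$ is a free product of finitely many, and at least three, non-trivial groups. Each of them is infinite cyclic or isomorphic to a finite subgroup of some~$\Gamma^v$.
\end{enumerate}
\end{Prop}

\begin{Proof}
Fix a vertex $v$ on level $2R+1$. By (\ref{Lambda}) the map $\lambda_v\colon F_v\to E$, $x\mapsto\lambda(x,v)$ is a homomorphism. Let $E'$ be its image. Identifying $T_v$ with $T$, we have $\varepsilon(E')=\Gamma^v$. For $x\in\ker\pi$ of length $\le R$ and any $t\in F$, Lemma \ref{ShortRel} gives
\begin{equation}\label{Kills}
\lambda_v(t^{-1}xt)\ =\ \lambda(t,v)^{-1}\,\lambda(x,tv)\,\lambda(t,v)\ =\ 1 .
\end{equation}

Consider the space of infinite words over~$X$. The fixed point set of any element of $\Gamma^v$ is closed, so its boundary is nowhere dense. By Baire's theorem some infinite word $\eta$ lies on none of these countably many boundaries. Let $w_n$ be its prefix of length~$n$. Then every element of $\Gamma^v$ which fixes $\eta$ is trivial on $T_{w_n}$ for large~$n$.

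Let $E_n\subset E'$ be the stabilizer of $w_n$, so that $E_\infty:=\bigcap_n E_n$ is the stabilizer of~$\eta$. If $E_\infty$ were finitely generated, it would act trivially on some~$T_{w_n}$. But take a vertex $w$ below $w_n$ which is not a prefix of~$\eta$. Then $\Rist(vw)$ provides elements of $\Gamma^v$ that fix $\eta$ and are non-trivial on~$T_{w_n}$. So $E_\infty$ is not finitely generated.

Let $D\subset E_\infty$ be given by Lemma \ref{Hall}. As $D$ is finitely generated, for large $n$ it acts trivially on $T_{w_n}$, and $E_n=D*H$ for some~$H$. Put $u:=vw_n$. Then $\lambda_v$ restricts to a surjection $\tau\colon F_u\to E_n$, and the action of $F_u$ on $T_u$ factors through the action of $E_n$ on~$T_{w_n}$. So $\tau$ is a splitting. Part (a) is (\ref{Kills}), and (b) holds because $\varepsilon$ embeds every finite subgroup of $E'$ into~$\Gamma^v$.
\end{Proof}

\subsection{Genus}\label{Genus}

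We now combine this with Theorem \ref{SemiRigid}, using the notation of Subsection \ref{Marked}. Let $U$ be a neighborhood of $\ker\pi$ in~$Z$. Choose $R$ such that $U$ contains every $N\in Z$ which has the same words of length $\le R$ as $\ker\pi$. Let $\tau\colon F_u\to D*H$ be a splitting as in Proposition \ref{Split}.

\begin{Lem}\label{Nearby}
For every $\ell\ge1$ there is a vertex $u'$ below $u$ with the following property. Let $\chi\colon D\to[\Rist(u'),\Rist(u')]$ be any non-trivial homomorphism with solvable image of derived length $\le\ell$. Then $\ker\pi^\chi$ lies in $\I\cap U$ and differs from $\ker\pi$.
\end{Lem}

\begin{Proof}
Choose $u'$ below the vertex $u_0$ of Lemma \ref{SmallSupport}, and so deep that every word of length $\le R$ outside $\ker\pi$ acts non-trivially on its level. By Lemma \ref{TwBasic} (a) such words lie outside $\ker\pi^\chi$. By Lemma \ref{TwBasic} (c) and Proposition \ref{Split} (a) the other words of length $\le R$ lie in $\ker\pi^\chi$. The rest is Theorem \ref{SemiRigid}.
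\end{Proof}

\begin{Prop}\label{Condensed}
Under either hypothesis of Theorem \ref{ThmMain}, the set $\I$ has no isolated point.
\end{Prop}

\begin{Proof}
Apply Lemma \ref{Nearby} with $\ell=1$. Under hypothesis (a) the group $D$ is free, so it maps onto $\Z$, and $[\Rist(u'),\Rist(u')]$ is non-trivial by Lemma \ref{NotSolv}. Under hypothesis (b) the group $D$ maps onto $C_p$, which embeds into $[\Rist(u'),\Rist(u')]$ by Lemma \ref{pGroups}. In both cases a suitable $\chi$ exists. As $\pi$ and $U$ were arbitrary, the proposition follows.
\end{Proof}

Propositions \ref{Continuum} and \ref{Condensed} together prove Theorem \ref{ThmMain}.

\subsection{Size}\label{Size}

In this subsection we assume hypothesis (b) of Theorem \ref{ThmMain}. We write $\beta\preccurlyeq\beta'$ if there is an integer $j\ge1$ with $\beta(n)\le\beta'(jn)$ for all~$n$. Two growth functions are \emph{comparable} if this relation holds in at least one direction.

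\begin{Lem}\label{BigBalls}
For every non-empty open set $U\subset Z$ there is an integer $C\ge1$ such that for every $k\ge1$ some $N\in U$ satisfies $\beta_N(Ck)\ge2^k$.
\end{Lem}

\begin{Proof}
Choose $\pi$ with $\ker\pi\in U$, and a splitting as in Subsection \ref{Genus}. Every factor of $D$ maps onto $C_p$, so $D$ maps onto $\Pi:=C_p*C_p*C_p$. Choose $x_1,x_2,x_3\in F_u$ whose images under $\tau$ lie in $D$ and map to generators of the three factors of~$\Pi$. Let $C$ be the maximum of their lengths.

The products of $k$ of these three generators with no two equal neighbors are at least $2^k$ distinct elements of~$\Pi$. A free product of finite $p$-groups is residually a finite $p$-group \cite{Gru}. So these elements remain distinct in some finite $p$-group quotient $P$ of~$\Pi$. Take $u'$ from Lemma \ref{Nearby} for the derived length of~$P$. By Lemma \ref{pGroups} we can embed $P$ into $[\Rist(u'),\Rist(u')]$. Let $\chi$ be the resulting homomorphism on~$D$. Then $N:=\ker\pi^\chi$ lies in~$U$. The corresponding products of the $\pi^\chi(x_i)$ have length $\le Ck$, and they act differently on~$T_u$.
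\end{Proof}

\begin{Thm}\label{Growth}
Assume in addition that $\Gamma$ has subexponential growth. Then the genus of $\Gamma$ contains $2^{\aleph_0}$ quotients of $F$ whose growth functions are subexponential and pairwise incomparable. If $\Gamma$ is a $p$-group or just infinite, they can be chosen with the same properties.
\end{Thm}

\begin{Proof}
For $j\ge1$ consider the open set
$$W_j\ :=\ \bigl\{(N,N')\in Z\times Z\bigm|\beta_N(n)>\beta_{N'}(jn)\hbox{ for some }n\bigr\}.$$
To see that it is dense, let $U,U'\subset Z$ be non-empty and open. Take $C$ for $U$ from Lemma \ref{BigBalls}, and take $N'\in\I\cap U'$. As $\Gamma$ has subexponential growth, we have $\beta_{N'}(jCk)<2^k$ for some~$k$. The lemma then gives $N\in U$ with $(N,N')\in W_j$.

Thus the pairs $(N,N')$ with $\beta_N\not\preccurlyeq\beta_{N'}$, whose entries both satisfy the conclusions of Lemmas \ref{GenericGenus} and \ref{GenericProps}, form a comeager subset of $Z\times Z$. The space $Z$ is perfect by Proposition \ref{Condensed}. By the theorem of Mycielski and Kuratowski \cite[Thm.~19.1]{Ke}, for any comeager subset of the square of a non-empty perfect Polish space there is a Cantor set all of whose pairs of distinct points lie in that subset. This Cantor set is the desired family.
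\end{Proof}

Theorem \ref{ThmGrig} is the case $\Gamma=\GG$ with $F$ of rank~$3$. The growth is not polynomial, since by Gromov's theorem \cite{Gro} a torsion group of polynomial growth is finite. The last sentence of Theorem \ref{ThmGrig} holds because quasi-isometric groups have equivalent growth functions.

\section{Quadratic polynomials}\label{Quadratic}

Let $X=\{0,1\}$, fix integers $r>s\ge0$, and let $\Gamma$ be generated by elements $a_1,\ldots,a_r$ with
\begin{equation}\label{Kneading}
a_i\ =\ \left\{\begin{array}{ll}
(a_r,1)\,\sigma\ \hbox{ or }\ (1,a_r)\,\sigma & \hbox{if $i=1$ and $s=0$,}\\[3pt]
\sigma & \hbox{if $i=1$ and $s>0$,}\\[3pt]
(a_s,a_r)\ \hbox{ or }\ (a_r,a_s) & \hbox{if $i=s+1>1$,}\\[3pt]
(a_{i-1},1)\ \hbox{ or }\ (1,a_{i-1}) & \hbox{otherwise.}
\end{array}\right.
\end{equation}
By Bartholdi--Nekrashevych \cite{BN}, the iterated monodromy group of every postcritically finite polynomial $z^2+c$ is isomorphic to such a group. Here $r$ is the length of the forward orbit of $c$, and $s$ is the number of its non-periodic points. We allow all choices in (\ref{Kneading}), whether or not they come from a polynomial. Weak branchness of these groups is known from \cite{BN}. We rederive it because we also need to locate involutions.

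\subsection{Basic properties}

Each generator occurs exactly once as a section in (\ref{Kneading}). So the generators have $r$ non-trivial sections in total on each level, and are bounded automata. All sections of elements of $\Gamma$ lie in $\Gamma$, so every $\Gamma^v$ is isomorphic to a subgroup of~$\Gamma$. Let $\St\subset\Gamma$ be the stabilizer of level $1$, let $\pr\colon\St\to\Gamma$ be the projection $(g_0,g_1)\mapsto g_0$, and let $A_i$ be the normal closure of $a_i$ in~$\Gamma$.

\begin{Lem}\label{Replicate}
\begin{enumerate}
\item[(a)] The map $\pr$ is surjective, and $\Gamma$ is transitive on every level.
\item[(b)] For $i\ne s,r$ we have $A_i\times1\subset A_{i+1}$.
\item[(c)] If $M_0,M_1,\ldots$ are subgroups of $\Gamma$ with $M_j\times1\subset M_{j+1}$ for all $j$, then every $\Rist(v)$ contains a copy of~$M_0$.
\end{enumerate}
\end{Lem}

\begin{Proof}
If $s>0$, the elements $a_2,\ldots,a_r$ and their conjugates by $\sigma$ project to a set containing all generators. If $s=0$, we have $a_1^2=(a_r,a_r)$. Moreover, for $i<r$ either $a_{i+1}$ or its conjugate by $a_1$ projects to a conjugate of $a_i$ by a power of~$a_r$. So $\pr$ is surjective in both cases. Since $a_1$ exchanges the two letters, transitivity follows by induction on the level. This proves~(a).

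In (b), either $a_{i+1}$ or its conjugate by $a_1$ has the form $(g,1)$ with $g$ conjugate to~$a_i$. Now conjugate by $\St$ and use~(a). In (c), the copy of $M_0$ acting below the word $0\cdots0$ of length $n$ lies in $M_n$, and we conclude by transitivity.
\end{Proof}

\subsection{Periodic case}

\begin{Prop}\label{Periodic}
If $s=0$ and $r\ge2$, then $\Gamma$ is weakly branch and torsion-free.
\end{Prop}

\begin{Proof}
For $i<j$ Lemma \ref{Replicate} provides elements $(a_i,1)$ and $(a_j,g)$ in $\Gamma$, whose commutator is $([a_i,a_j],1)$. Conjugating by $\St$ we obtain $[\Gamma,\Gamma]\times1\subset[\Gamma,\Gamma]$. This group is non-trivial, because $a_2\ne1$ acts on only one half of $T$ and $a_1$ exchanges the halves. So $\Gamma$ is weakly branch by Lemma \ref{Replicate} (c).

By Pink's semirigidity theorem and his description of the maximal abelian quotient \cite[Thms.~2.4.1 and 2.2.7]{Pi}, the images of the $a_i$ form a basis of the profinite abelianization $\Z_2^r$ of the closure of~$\Gamma$. Hence there is a homomorphism $e\colon\Gamma\to\Z$ with $e(a_1)=1$ and $e(a_i)=0$ for $i>1$. An element outside $\St$ has odd image under $e$, so it has infinite order. Now consider any $g\ne1$ in $\Gamma$ and the last level which it fixes pointwise. Some section of $g$ on that level lies outside $\St$. So $g$ has infinite order too.
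\end{Proof}

\subsection{Strictly pre-periodic case}

Assume that $s>0$. Induction on the level shows that all $a_i^2$ are trivial, so the generators are involutions.

\begin{Lem}\label{PreA}
If $s\ge2$, there is a subgroup $M\subset\Gamma$ with $M\times1\subset M$ which contains an involution.
\end{Lem}

\begin{Proof}
As in \cite[\S3.2]{Pi}, let $K$ be the normal closure of $a_sa_r$ and all $a_i$ with $i\ne s,r$. It has index at most $2$ and contains~$A_1$. Put $M:=[A_1,K]$ and $P:=[A_1,\Gamma]\subset\St$.

The group $A_1/M$ is abelian and generated by involutions, and $\Gamma$ acts on it through $\Gamma/K$. An automorphism $\gamma$ of order at most $2$ of a vector space over $\mathbb{F}_2$ satisfies $(\gamma-1)^2=0$. Therefore $[\Gamma,P]\subset M$.

The group $\pr(P)$ is normal in~$\Gamma$. It contains $a_i$ for $i\ne s,r$, because $[a_1,a_{i+1}]=(a_i,a_i)$. It contains $a_sa_r$, because $\pr([a_1,a_{s+1}])=(a_sa_r)^{\pm1}$. So it contains~$K$. For $y\in A_1$ and $x\in K$ we can thus choose $(x,x')\in P$. Also $(y,1)\in\Gamma$ by Lemma \ref{Replicate} (b). Then $([y,x],1)=[(y,1),(x,x')]\in[\Gamma,P]\subset M$. This proves $M\times1\subset M$.

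Finally, $g:=[a_1,a_2]=(a_1,a_1)$ is an involution. The element $(g,1)$ is the commutator of $(a_1,1)$ with an element of $\pr^{-1}(a_2)$, so it lies in $[\Gamma,\Gamma]\subset K$. Hence the involution $(g,g)=[a_1,(g,1)]$ lies in~$M$.
\end{Proof}

\begin{Lem}\label{PreB}
If $s=1$ and $r\ge3$, there are subgroups $M_j\subset\Gamma$ with $M_j\times1\subset M_{j+1}$ for all $j\ge0$ such that $M_0$ contains an involution.
\end{Lem}

\begin{Proof}
Put $i^+:=i+1$ for $i<r$, and $r^+:=2$. For all $i$ we have $A_{i^+}\subset\St$ and $\pr(A_{i^+})\supset A_i$. With Lemma \ref{Replicate} (b) it follows that
$$[A_i,A_k]\times1\ \subset\ [A_{i^+},A_{k^+}]$$
whenever $i$ or $k$ differs from both $1$ and~$r$. This condition holds for the pair $(1,2)$. It also holds for all its successors, which are pairs of distinct elements of $\{2,\ldots,r\}$. So we obtain a sequence as required with $M_0=[A_1,A_2]$.

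Since $r\ge3$, the element $(a_1a_r)^2=(a_{r-1},a_{r-1})$ is an involution. The two sections of $(a_1a_2)^2\in M_0$ are $(a_1a_r)^{\pm1}$. Thus $(a_1a_2)^4$ is an involution in~$M_0$.
\end{Proof}

Combining these two lemmas with Lemma \ref{Replicate} (c) we deduce:

\begin{Prop}\label{Preperiodic}
If $s>0$ and $r\ge3$, then $\Gamma$ is weakly branch and every $\Rist(v)$ contains an involution.
\end{Prop}

\subsection{Small cases}

The only pairs $(r,s)$ not covered by Propositions \ref{Periodic} and \ref{Preperiodic} are $(1,0)$ and $(2,1)$. They occur precisely for $c=0$ and $c=-2$.

\begin{Prop}\label{Small}
In these two cases $\Gamma$ is profinitely rigid.
\end{Prop}

\begin{Proof}
The group $\Gamma$ is infinite, and is generated by one element, respectively by two involutions. So it is infinite cyclic, respectively infinite dihedral. Let $\Lambda$ lie in its genus. In the first case $\Lambda$ embeds into $\widehat\Z$, so it is a finitely generated abelian group with completion $\widehat\Z$, and $\Lambda\cong\Z$. In the second case $\Lambda$ embeds into $\widehat\Z\rtimes\{\pm1\}$. The subgroup $\Lambda\cap\widehat\Z$ has index $2$ and is infinite cyclic by the first case. Every other element is an involution which inverts it. So $\Lambda$ is infinite dihedral.
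\end{Proof}

In all remaining cases Theorem \ref{ThmMain} applies. Its hypothesis (a) holds in the periodic case by Proposition \ref{Periodic}. Its hypothesis (b) holds in the strictly pre-periodic case by Proposition \ref{Preperiodic}, because every finite group of automorphisms of the binary tree is a $2$-group. This completes the proof of Theorem \ref{ThmQuad}.

\end{document}
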